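\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The least degree of a central polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d_n$ be the least degree of a central polynomial for the algebra of $n\times n$ matrices over a field of characteristic $0$. The classical lower bound is $d_n\ge 2n$. We prove that $d_n\ge 4n-o(n)$. The constant $4$ is best possible, so that $d_n/n$ tends to $4$. The main tool is a theorem on arbitrary multilinear matrix invariants of degree $O(n)$: such an invariant takes a nonzero value on matrix units of which all but a small proportion lie in small diagonal blocks.
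\end{abstract}

\thanks{2020 {\em Math. Subj. Class.} Primary 16R10. Secondary 16R30, 16R60, 20C30.}
\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $0$. A noncommutative polynomial with zero constant term is called a {\it central polynomial} for $M_n(k)$ if its values on $M_n(k)$ are scalar matrices, not all zero. Kaplansky \cite{Kap} asked whether such polynomials exist for every $n$. They were constructed by Formanek \cite{F1} and Razmyslov \cite{Raz}, and have been a basic tool in the theory of PI-rings ever since. They may also be viewed as functional identities with values in the center. Bre\v sar and \v Spenko \cite{BS} solved the identity $\sum_i x^iq_i(x)x^{m-i}\in k$ for traces of multilinear maps $q_i$. Its nonzero values all come from the adjugate, and they first appear in degree $n$, with $x\,{\rm adj}(x)=\det(x)$. The adjugate, however, is built from traces. What degree is needed if we allow any number of variables, but only the algebra operations?

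Write $d_n$ for the least degree of a central polynomial for $M_n(k)$. It is classical that $d_2=4$, and Drensky and Kasparian \cite{DK1,DK2} proved that $d_3=8$ (see also \cite{Bon}). Formanek's polynomial has degree $n^2$. This was lowered to $13$ for $n=4$ in \cite{DP}, and to $(n-1)^2+4$ in \cite{Dr}. Formanek \cite{F2} conjectured that $d_n=(n^2+3n-2)/2$. Much less has been known about lower bounds. The standard argument with matrix units gives $d_n\ge 2n$. As far as we know, the only published bounds exceeding this by more than a constant concern polynomials of a special shape; see the recent account by Drensky and Kostadinov \cite{DKo}. The main goal of this paper is to prove that
$$d_n\ge 4n-o(n)$$
and thereby to determine $d_n$ asymptotically (Theorem \ref{MT}). To show that the constant $4$ is optimal, we include a short proof that $d_n\le 4n-1$ (Proposition \ref{upper}). This is a simple combination of the Amitsur--Levitzki theorem with a transformation due to Razmyslov, and we claim no priority for it. Our contribution is the lower bound.

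As in \cite{Swan}, we regard a substitution of matrix units as a directed graph on $n$ vertices. Suppose that a central polynomial does not vanish on such a graph. A set of $j$ vertices that is entered and left only once then yields a central polynomial for $M_j(k)$, so the values of $d_2$ and $d_3$ impose local restrictions on the graph. In Section \ref{s3} we show that these force about four edges per vertex in every set of vertices with few outgoing edges, provided that there are many vertices of degree one elsewhere. Such vertices are found in Section \ref{s4}. The second goal of the paper, reached in Sections \ref{s5} and \ref{s6}, is to find a graph that can be cut into small pieces by removing few edges. This turns out to be possible for every invariant of degree $O(n)$ (Theorem \ref{split}).

Linearization shows that $d_n$ is attained by a multilinear polynomial. For such a polynomial, being scalar-valued and being an identity are linear conditions with rational coefficients. Hence $d_n$ does not depend on $k$, and in the proofs we take $$k=\C.$$

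\section{Invariant theory preliminaries}\label{s2}

Let $V=\C^n$. The elements of $[n]=\{1,\ldots,n\}$ index its standard basis and will be called {\em vertices}. Let $X,Y$ be finite sets, not necessarily disjoint, with $|X|=|Y|=s$. A {\em tensor of size $s$} on $(X,Y)$ is a $GL_n$-equivariant linear map $B:V^{\otimes Y}\to V^{\otimes X}$. Its matrix entries $B(\alpha,\beta)$ are indexed by pairs of maps $\alpha:X\to[n]$, $\beta:Y\to[n]$. We call $(\alpha,\beta)$ a {\em configuration of $B$} if $B(\alpha,\beta)\ne0$.

An element $a\in X\cap Y$ is a {\em letter}, and is pictured as an edge from $\alpha(a)$ to $\beta(a)$. The other elements of $X\cup Y$ are {\em legs}. If $X=Y$, a tensor is the same as a multilinear function of matrices $x_a$, $a\in X$, that is invariant under conjugation; $B(\alpha,\beta)$ is its value at the matrix units $x_a=e_{\alpha(a)\beta(a)}$. In general we can view $B$ as such a function by pairing the legs in $X$ with the legs in $Y$. Each pair gives one more matrix variable, which is not counted as a letter.

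Fix a configuration of $B$ and a set $A\subseteq[n]$. Equivariance under diagonal matrices shows that $X_A=\alpha^{-1}(A)$ and $Y_A=\beta^{-1}(A)$ have the same cardinality. We set
$$s(A)=|X_A|,\qquad \kappa(A)=|X_A\setminus Y_A|.$$
Thus $s(A)-\kappa(A)$ edges lie inside $A$, and if there are no legs, then $\kappa(A)$ is the number of edges leaving $A$. The {\em degree} of a vertex $i$ is $s(\{i\})$, and a vertex of degree $1$ is a {\em leaf}. The degrees, in decreasing order, form the {\em degree sequence}. If we let the values of $\alpha$ on $X_A$ and of $\beta$ on $Y_A$ vary in $A$ and keep all other values fixed, we get a nonzero tensor $B_A$ on $(X_A,Y_A)$ with vertex set $A$. We call it the {\em restriction} of $B$ to $A$. Each configuration of $B_A$ extends to one of $B$, with the same values of $s$ and $\kappa$ on subsets of $A$.

Let $\F=\F(X,Y)$ be the space of complex functions on the bijections $\sigma:Y\to X$, with $\|f\|^2=\sum_\sigma|f(\sigma)|^2$. Each $f\in\F$ defines a tensor
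$$[f](\alpha,\beta)=\sum_{\sigma:\ \alpha\sigma=\beta}f(\sigma).$$
We write $S^\lambda$ for the Specht module of a partition $\lambda$ of $s$, and $\dim\lambda$ for its dimension. The {\em content} of the box in row $i$ and column $j$ is $\ct(i,j)=j-i$. We need three standard facts; see \cite[Chapter 9]{Pro} and \cite{OV}.

\begin{enumerate}
\item[(R1)] As an $S_X\times S_Y$-module, $\F$ is the orthogonal sum of components $\F_\lambda\cong S^\lambda\otimes S^\lambda$. Every tensor has the form $[f]$, and $[f]=0$ if and only if $f_\lambda=0$ for all $\lambda$ with at most $n$ rows. The $\lambda$ with $[f_\lambda]\ne0$ are called the {\em types} of $[f]$.
\item[(R2)] The highest weight vectors of weight $\lambda$ in $V^{\otimes X}$ form a copy of $S^\lambda$. We regard them as functions of $\alpha$. Every type of $B$ is a degree sequence of $B$, and every degree sequence is dominated by a type. If $\lambda$ is maximal in the dominance order among the degree sequences of $B$, then the entries of $B$ for which each vertex $i$ has degree $\lambda_i$ form a nonzero element of $S^\lambda\otimes S^\lambda$.
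\item[(R3)] Under the stabilizer of $a\in X$, the module $S^\lambda$ is the sum of the distinct modules $S^\mu$ obtained by removing one box. The sum of transpositions $L_a=\sum_{b\ne a}(a\,b)$ acts on $S^\mu$ as the content of that box. If $X$ is linearly ordered, the Jucys--Murphy elements $J_a=\sum_{b<a}(a\,b)$ commute. Their eigenvalues on a common eigenvector in $S^\lambda$ are the contents of the boxes of $\lambda$, each box occurring once.
\end{enumerate}

\section{Admissible tensors}\label{s3}

We call a tensor {\em admissible} if, in each of its configurations, every set $A$ of one, two or three vertices satisfies
$$\kappa(A)\ge2,\qquad\text{or}\qquad \kappa(A)=1\ \text{ and }\ s(A)\ge4|A|-4 .$$
In particular, no vertex has degree $0$. Restrictions of admissible tensors are admissible.

\begin{lemma}\label{local}
Let $c$ be a multilinear central polynomial for $M_n(\C)$, $n\ge4$, and write $c=B\cdot1$ on $M_n(\C)$. Then $B$ is admissible.
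\end{lemma}

\begin{proof}
Take a configuration of $B$ and a set $A$ with $1\le|A|\le3$. If $\kappa(A)=0$, no edge joins $A$ to its complement. Then the value of $c$ is supported in $A\times A$ or in the complementary diagonal block, so it is not a nonzero scalar.

Let $\kappa(A)=1$. One letter $e_{iu}$ leaves $A$, and one letter $e_{u'i'}$ enters it. Replace them by $\xi e_u^T$ and $e_{u'}\eta^T$ with $\xi,\eta\in\C^A$, and replace the $s(A)-1$ letters inside $A$ by arbitrary matrices $y$ on $\C^A$. The $A\times A$ block of each monomial is then a scalar multiple of some $w_1(y)\xi\eta^Tw_2(y)$, with a coefficient independent of $y,\xi,\eta$. So this block of $c$ equals $c'(y,\xi\eta^T)$ for a multilinear polynomial $c'$ of degree $s(A)$. By linearity in the last argument, $c'$ is a central polynomial for $M_{|A|}(\C)$. Hence $s(A)\ge d_{|A|}$, and it remains to recall that $d_2=4$ and $d_3=8$ \cite{DK1,DK2}.
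\end{proof}

In the next two lemmas, $B$ is an admissible tensor on $(X_0\sqcup X_1,Y_0\sqcup Y_1)$ with $n=j+m$ vertices, where $j\ge1$. We assume that $X_0$ and $Y_0$ consist of $m$ legs each, that $B$ is alternating in $X_0$ and in $Y_0$, and that $|X_1|=s\le m$. Pair $X_0$ with $Y_0$ to form matrix variables $z_1,\ldots,z_m$, and pair the remaining legs in any way.

An {\em arrangement} is a distribution of the $s$ variables other than the $z_i$, each used once, into an unordered collection of nonempty words and cyclic words. A {\em junction} is a place between two consecutive variables of a word or of a cyclic word. An arrangement with $p$ words has $s-p$ junctions. For matrices of order $l$, let $D(x_1,\ldots,x_l)$ be the coefficient of $t_1\cdots t_l$ in $\det(\sum t_ix_i)$.

\begin{lemma}\label{expand}
There are scalars $a_\rho$ such that
$$B=\sum_\rho a_\rho\,D(w_1,\ldots,w_j,z_1,\ldots,z_m)\prod_v\tr(v).$$
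Here $\rho$ runs over the arrangements with exactly $j$ words $w_1,\ldots,w_j$, and $v$ over the cyclic words of $\rho$.
\end{lemma}

\begin{proof}
Use the isomorphism $\Lambda^mV\cong\Lambda^jV^*\otimes\det$ and its dual on $X_0$ and $Y_0$. By the first fundamental theorem, $B$ is a linear combination of complete contractions of $s$ matrices and two alternating tensors of order $j$. If $j-p$ indices of one alternating tensor are contracted directly with the other, the contraction is described by an arrangement with $p$ words. For $p=j$ we get the terms in the statement. We must exclude $p<j$.

Let $\rho$ occur with a nonzero coefficient and have the least number $p$ of words. Choose $H\subseteq[n]$ with $|H|=m$, and substitute the matrices $e_{ii}$, $i\in H$, for $z_1,\ldots,z_m$. Assign distinct vertices of $H$ to the junctions of $\rho$, and distinct vertices outside $H$ to its words. Substitute matrix units for the other variables so that each word and cyclic word becomes a cycle through its junctions, each word beginning and ending at its own vertex. We call this the {\em standard placement} of $\rho$.

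An arrangement contributes to the value of $B$ only if its words begin and end outside $H$. It then has at most $p$ words, hence exactly $p$, and all its junctions are forced. Thus only $\rho$ contributes, and the value is nonzero. If $p<j$, some vertex has degree $0$, contrary to admissibility.
\end{proof}

\begin{lemma}\label{short}
Let $a_\rho\ne0$. Among the words of $\rho$ that consist of letters only, none has length $1$ or $2$, and at most one has length $3$.
\end{lemma}

\begin{proof}
Take any arrangement with $j$ words, and $p$ of its words that consist of letters only. Let $E$ be the set of their letters, and let $\rho'$ be the rest of the arrangement. Put $\rho'$ and the $z_i$ in standard placement. Let $A$ consist of the $p$ unused vertices outside $H$ and of $u\in\{0,1\}$ vertices of $H$ that carry no junction. Such a vertex exists because $s-j<m$. Let the letters of $E$ range over the matrices on $\C^A$; if $u=1$, let the variable $z$ placed at the chosen vertex of $H$ do the same. As in the preceding proof, only arrangements containing $\rho'$ contribute, and $B$ becomes
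\begin{equation}\label{rel}
\sum_\tau a_{\rho'\cup\tau}\,D(w_1,\ldots,w_p,z)\prod_v\tr(v).
\end{equation}
Here $\tau$ runs over the arrangements of $E$ with $p$ words, and $z$ is omitted if $u=0$. We have $|A|=p+u$, $s(A)=|E|+u$ and $\kappa(A)=u$. By admissibility, \eqref{rel} vanishes in each of the following cases:
$$p=1,\ u=0;\qquad p=1,\ u=1,\ |E|=2;\qquad p=2,\ u=1,\ |E|=6.$$

The first case with $|E|=1$ excludes words of length $1$. The second now reads $D(axy+a'yx,z)=0$ on $2\times2$ matrices. It gives $a=a'=0$ and excludes words of length $2$.

In the third case, only pairs of words of length $3$ remain. Write their coefficients as $a(w_1,w_2)=a(w_2,w_1)$. The first case with $|E|=3$ shows that the sum of $a(w_1,w_2)$ over the orderings of the letters of $w_1$ is $0$. Substitute upper triangular $3\times3$ matrices for the letters, and let $z=e_{31}$. Then
$$D(w_1,w_2,z)=(w_1)_{12}(w_2)_{23}+(w_2)_{12}(w_1)_{23}-(w_1)_{13}(w_2)_{22}-(w_2)_{13}(w_1)_{22}.$$
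A diagonal entry of a word does not depend on the order of its letters, so all terms containing a diagonal entry cancel in the sum. Consequently the $(1,3)$ entry of $\sum a(w_1,w_2)w_1w_2$, summed over ordered pairs, vanishes on upper triangular matrices.

Substitute $e_{11},e_{12},e_{22},e_{23},e_{33}$ for the six letters, using one of the three diagonal units twice. This shows that $a$, as a function of a word of length $6$, changes sign under each of the transpositions $(1\,2),(3\,4),(5\,6)$ of positions. It is also invariant under $\pi=(1\,4)(2\,5)(3\,6)$, so it changes sign under $(4\,5)$ and $(2\,3)$ as well. Thus $a$ is alternating. Since $\pi$ is odd, $a=0$.
\end{proof}

\begin{proposition}\label{four}
Consider a configuration of an admissible tensor and a set $A$ of vertices. If there are at least $3s(A)$ leaves outside $A$, then
$$s(A)+3\kappa(A)\ge4|A|-1.$$
\end{proposition}

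\begin{proof}
We may assume that $j=|A|\ge1$. Put $m=s=s(A)$ and $\kappa=\kappa(A)$. At most $2s$ leaves are joined to $A$ by an edge, so we can choose a set $H$ of $m$ leaves outside $A$ that are not. By admissibility there is no edge inside $H$. Hence $X_0=X_H$ and $Y_0=Y_H$ consist of legs of the restriction to $A\cup H$.

The restriction to two leaves is a combination of the identity and the flip of $V\otimes V$. It vanishes when one of the two vertices has degree $0$, so it is alternating on each side. Therefore alternating the restriction to $A\cup H$ over $X_0$ and over $Y_0$ multiplies its entry at our configuration by $(m!)^2$. The resulting tensor is nonzero. It is admissible, since only legs were permuted.

By Lemma \ref{expand}, some $a_\rho$ is nonzero. Exactly $\kappa$ of the $s$ variables in $\rho$ are not letters, so at least $j-\kappa$ words consist of letters only. Lemma \ref{short} gives $s-\kappa\ge4(j-\kappa)-1$.
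\end{proof}

\section{The existence of leaves}\label{s4}

In this section $B$ is a nonzero multilinear invariant of $d$ matrices which is {\em proper}, meaning that it vanishes whenever one argument is $1$. For $r\ge1$ we set
$$\Delta_r=\max_\lambda\sum_{i=1}^n\max(r-\lambda_i,0),$$
where $\lambda$ runs over the degree sequences of $B$. The sum increases with $\lambda$ in the dominance order, so the maximum is attained at a maximal degree sequence. We shall bound the number of edges between vertices of low degree in two ways.

\begin{lemma}\label{few}
In a configuration of $B$ with a maximal degree sequence, at most $r^2\Delta_r$ edges have both ends at vertices of degree $r$.
\end{lemma}

\begin{proof}
Let $A$ be the set of vertices of degree $r$, and let $E\ne\emptyset$ be the set of letters inside $A$. By maximality, all degrees in all configurations of $B_A$ are equal to $r$. So the only type of $B_A$ is the rectangle $\nu$ with $|A|$ rows and $r$ columns.

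The module $S^\nu$ embeds in the product of the sign character and a tensor power of $\C^r$. Hence, under the permutations of $E$, the module $S^\nu\otimes S^\nu$ embeds in a sum of copies of $(\C^{r^2})^{\otimes E}$. Choose a basis tensor that occurs in $B_A$. It carries the same basis vector of $\C^{r^2}$ at all positions of some set $I\subseteq E$ with $|I|\ge|E|/r^2$. The symmetrization of $B_A$ over $I$ is therefore nonzero.

Thus $B_A$ remains nonzero when a suitable invertible matrix $x$ is substituted for all letters of $I$. As $\nu$ is a full rectangle, applying $x^{-1}$ to all tensor factors in $X_A$ only multiplies $B_A$ by a power of $\det x$. So we may take for $x$ the identity $1_A$ of $\C^A$.

Since $B$ is proper, replacing an argument $1_A$ by $1-1_A$ only changes its sign. Doing this for all letters of $I$, we obtain a configuration of $B$ with $s(A)=r|A|-|I|$. Hence $|I|\le\Delta_r$.
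\end{proof}

\begin{lemma}\label{prob}
Let $\lambda$ be a partition of $d=|X|$ with at most $n$ rows, let $a\in X$, and let $1\le j\le n$. Every unit vector $v\in S^\lambda\subseteq V^{\otimes X}$ of weight $\lambda$ satisfies
$$\sum_{\alpha(a)>n-j}|v(\alpha)|^2\le\frac jn\exp\Bigl(\frac d{j^2}\Bigr).$$
\end{lemma}

\begin{proof}
The quadratic form on the left is invariant under the stabilizer of $a$. By (R3) we may assume that $L_av=\theta v$, where $\theta\ge1-n$. Put
$$p_i=\sum_{\alpha(a)=i}|v(\alpha)|^2,\qquad P_i=\sum_{l\ge i}p_l,\qquad
t_{il}=\sum_{\alpha(a)=i}\ \sum_{b\ne a,\ \alpha(b)=l}\overline{v(\alpha)}\,v(\alpha\circ(a\,b)).$$
Then $\theta p_i=\sum_lt_{il}$, $t_{ii}=(\lambda_i-1)p_i$, and $t_{il}=\overline{t_{li}}$. For $l<i$ the vector $v$ is killed by $e_{li}\in\mathfrak{gl}_n$. This means that
$$v(\alpha)+\sum_{\alpha(b)=l}v(\alpha\circ(a\,b))=0\qquad\text{whenever }\alpha(a)=i,$$
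and hence $t_{il}=t_{li}=-p_i$. It follows that
$$P_{i+1}=(\lambda_i-i-\theta)p_i\le(\lambda_i+n-i-1)(P_i-P_{i+1}).$$
Therefore
$$P_{n-j+1}\le\prod_{i=1}^{n-j}\Bigl(1-\frac1{\lambda_i+n-i}\Bigr)\le\exp\Bigl(-\sum_{i=1}^{n-j}\frac1{n-i}+\frac d{j^2}\Bigr),$$
and the last sum is at least $\log(n/j)$.
\end{proof}

The averaging in the next proof is in the spirit of Garland's method \cite{Gar}.

\begin{proposition}\label{leaves}
For every $\eps>0$ there is $\delta>0$ such that the following holds for all large $n$. If $B$ is nonzero, proper and admissible, and $d\le(4-\eps)n$, then some configuration of $B$ has at least $\delta n$ leaves.
\end{proposition}

\begin{proof}
No vertex has degree $0$, so $\Delta_2$ is the largest number of leaves. If the claim fails, there is a sequence of such $B$ with $n\to\infty$ and $\Delta_2=o(n)$. As $\Delta_4\ge4n-d\ge\eps n$, it suffices to prove that $\Delta_r=o(n)$ implies $\Delta_{r+1}=o(n)$ for $r=2,3$.

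Let $\lambda$ be a maximal degree sequence at which $\Delta_{r+1}$ is attained. Let $A$ be the set of $i\in[n]$ with $\lambda_i\le r$, and put $j=|A|$. Then $\Delta_{r+1}\le\Delta_r+j$, so we have to show that $j=o(n)$. Suppose instead that $j/n$ is bounded away from $0$ along a subsequence.

Let $b\in S^\lambda\otimes S^\lambda$ be the element from (R2), scaled to have norm $1$. Let $Q_a$ be the compression to $S^\lambda$ of the operator of multiplication by the indicator of $\alpha(a)\in A$. Then $\sum_aQ_a$ is the scalar $s(A)\ge2j-\Delta_r$. By Lemma \ref{prob}, $Q_a\le q$ for a number $q=j/n+O(1/n)$. Hence $(q-Q_a)\otimes(q-Q_a)\ge0$. The mean number of edges inside $A$, with respect to the weights $|b(\alpha,\beta)|^2$, is therefore
$$\sum_a\langle(Q_a\otimes Q_a)b,b\rangle\ge2q\,s(A)-q^2d\ge\frac{j^2}{n^2}(4n-d)-o(n).$$
This is at least a positive multiple of $n$.

On the other hand, at most $\Delta_r$ vertices have degree less than $r$. By Lemma \ref{few}, each of these configurations has at most $(r^2+2r)\Delta_r=o(n)$ edges inside $A$, a contradiction.
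\end{proof}

\section{Shortening the columns}\label{s5}

To cut a configuration into pieces we shall need spare vertices. A tensor whose types have $n$ rows has none. The lemma of this section creates some, at the price of a small change in the configurations. Here and in the next section we fix an integer $C\ge1$ and put $h=\lfloor n^{3/4}\rfloor$. All estimates are for $n\to\infty$ and are uniform in the tensor.

\begin{lemma}\label{shorten}
Let $B$ be a nonzero tensor of size $s\le Cn$ on $(X,Y)$. Then there are $X'\subseteq X$, $Y'\subseteq Y$ and a unit vector $f\in\F(X',Y')$ such that:
\begin{enumerate}
\item[(a)] the sum of $\|f_\mu\|^2$ over all $\mu$ with more than $n-h$ rows is $o(1)$;
\item[(b)] every configuration of $[f]$ can be turned into a configuration of $B$ by defining or changing $o(n)$ values of $\alpha$ and $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $B=[g]$, where $g_\lambda=0$ for all $\lambda$ with more than $n$ rows. If $s\le n-h$, we simply normalize $g$. So let $s>n-h$.

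We first choose a polynomial $q$ with
$$q\ge1\ \text{on }[-n,Cn],\qquad q\le3\ \text{on }[3h-n,Cn],\qquad q\ge n^{7C}\ \text{on }[-n,2h-n].$$
Take $q(t)=2+T_l(u(t))$, where $T_l$ is the Chebyshev polynomial and $u$ is the decreasing affine map of $[3h-n,Cn]$ onto $[-1,1]$. Since $T_l(1+\theta)\ge\frac12(1+\sqrt{2\theta})^l$ for $\theta\ge0$, a degree $l=O(\sqrt{n/h}\,\log n)$ suffices. Put $w(t)=(n+t)q(t)$.

For $x\in X$ and $y\in Y$, let $R_{xy}:\F(X,Y)\to\F(X\setminus\{x\},Y\setminus\{y\})$ be the restriction to the bijections with $\sigma(y)=x$. Summing the entries of $[g]$ over $\alpha(x)=\beta(y)\in[n]$ gives the tensor $[R_{xy}(n+L_x)g]$. Indeed, a bijection with $\sigma(y)=x$ acquires the factor $n$, and every other one is obtained from a unique such bijection by a transposition $(x\,x')$. Moreover, $q(L_x)$ is a combination of permutations that move at most $l+1$ points. Hence every configuration of $[R_{xy}w(L_x)g]$ becomes one of $[g]$ after defining or changing at most $l+2$ values.

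We apply $T=4Ch$ operations of the form $R_{xy}w(L_x)$ in succession. Since $T(l+2)=O(n^{7/8}\log n)$, the result satisfies (b) whichever pairs $(x,y)$ are used.

It remains to choose the pairs. Let $\Pi_{x,\mu}$ be the $\mu$-isotypic projection for the stabilizer of $x$. If $\lambda$ is $\mu$ with one box added, then $\sum_x\Pi_{x,\mu}$ acts on $S^\lambda$ as the scalar $s\dim\mu/\dim\lambda$. Since $\sum_y\|R_{xy}g'\|^2=\|g'\|^2$ for every $g'$, (R3) gives
$$\sum_{x,y}\|(R_{xy}w(L_x)g)_\mu\|^2=\sum_x\|\Pi_{x,\mu}w(L_x)g\|^2=s\sum_\lambda\frac{\dim\mu}{\dim\lambda}\,w(\ct(\lambda/\mu))^2\|g_\lambda\|^2 .$$
Iterate this formula. The squared norms of the $\mu$-components of the results, summed over all sequences of $T$ pairs, are proportional to
\begin{equation}\label{mass}
\sum_\lambda\|g_\lambda\|^2\,p(\lambda,\mu)\prod_{\square\in\lambda/\mu}w(\ct\square)^2 .
\end{equation}
Here $p(\lambda,\mu)$ is the probability of reaching $\mu$ from $\lambda$ by removing $T$ boxes, a step $\nu\to\nu'$ having probability $\dim\nu'/\dim\nu$. Each such probability is at least $1/s$, because $S^\nu$ is contained in the module induced from $S^{\nu'}$.

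Fix $\lambda$ with at most $n$ rows. Call a box {\em low} if it lies below row $n-3h$. There are at most $3hs/(n-3h)\le T$ low boxes, and every other box has content at least $3h-n$. Let $\Lambda$ be the product of $q(\ct\square)$ over the low boxes. Choosing $\mu$ so that $\lambda/\mu$ contains all low boxes, we get a term of \eqref{mass} that is at least $\|g_\lambda\|^2s^{-T}\Lambda^2$.

A diagram $\mu$ with more than $n-h$ rows retains, in its first column, at least $h$ low boxes of content at most $2h-n$. All such $\mu$ together therefore contribute at most
$$\|g_\lambda\|^2\bigl(3(C+1)n\bigr)^{2T}\Lambda^2n^{-14Ch}.$$
The ratio of this bound to the preceding one is at most $n^{-2Ch+o(h)}$, which tends to $0$. Hence some sequence of pairs gives a nonzero vector which, when normalized, satisfies (a).
\end{proof}

\section{A decomposition theorem for invariants}\label{s6}

We now color the elements of a permutation so that the color depends only on a few successive elements of a cycle. Fix positive integers $N,M$. A {\em color} is an element of $[M]^N$, and $\gamma=M^N$ is the number of colors. Implied constants may depend on $C,N,M$.

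Let $X$ be a linearly ordered set with $|X|\le Cn$, and let $\F=\F(X,X)$. For a labeling $\xi:X\to[M]$ and a permutation $\sigma$ of $X$, put
$$\chi_{\xi,\sigma}(a)=\bigl(\xi(a),\xi(\sigma a),\ldots,\xi(\sigma^{N-1}a)\bigr).$$
For fixed $\xi$, we divide the permutations into {\em cells} according to the pair of colorings $(\chi,\chi')=(\chi_{\xi,\sigma},\chi_{\xi,\sigma}\circ\sigma)$.

The cell of $(\chi,\chi')$ consists of all $\tau$ with $\chi\tau=\chi'$. Indeed, $\chi(a)$ is $\xi(a)$ followed by the first $N-1$ entries of $\chi'(a)$, so $\chi\tau=\chi'$ implies $\chi=\chi_{\xi,\tau}$ by induction on the entries. A cell is thus a product, over the colors $c$, of the sets of bijections $\chi'^{-1}(c)\to\chi^{-1}(c)$. By (R1), a function on a cell splits into orthogonal components indexed by families of partitions $(\mu_c)$.

Let $\mathcal K$ be the space of functions of $(\xi,\sigma)$, with $\|g\|^2=\mathbb E_\xi\sum_\sigma|g(\xi,\sigma)|^2$ for uniformly random $\xi$. Define an isometry $W:\F\to\mathcal K$ by $(Wf)(\xi,\sigma)=f(\sigma)$, and operators on $\mathcal K$ by
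$$(J'_ag)(\xi,\sigma)=\sum_{b<a,\ \chi_{\xi,\sigma}(b)=\chi_{\xi,\sigma}(a)}g(\xi,(a\,b)\sigma).$$
On each cell, the $J'_a$ are the Jucys--Murphy elements of the individual colors.

\begin{lemma}\label{inter}
$\|\gamma J'_aW-WJ_a\|=O(\sqrt n)$, uniformly in $a$.
\end{lemma}

\begin{proof}
The value of $(\gamma J'_aW-WJ_a)f$ at $(\xi,\sigma)$ is $\sum_{b<a}\zeta_bf((a\,b)\sigma)$. Here $\zeta_b=\gamma-1$ if $a$ and $b$ have the same color, and $\zeta_b=-1$ otherwise. For fixed $\sigma$, call $\{b,\sigma b,\ldots,\sigma^{N-1}b\}$ the {\em window} of $b$. Each window meets the windows of at most $2N$ elements. We split the sum into three parts.

The first part consists of the $b$ whose window meets that of $a$. By the Cauchy--Schwarz inequality, its squared absolute value is at most $2N\gamma^2\sum_b|f((a\,b)\sigma)|^2$. Summing over $\sigma$ gives $O(n)\|f\|^2$.

The second part consists of the remaining $b$ whose window has $N$ elements. The color of such a $b$ is uniformly distributed. Hence $\mathbb E_\xi\zeta_b\zeta_{b'}=0$ whenever $b,b'$ belong to this part and have disjoint windows. So the mean square of this part obeys the same bound as the first.

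In the third part, $b$ lies on a cycle of length less than $N$ that does not contain $a$. Then $\tau=(a\,b)\sigma$ satisfies $\tau^ib=a$ for some $0<i<N$. Each $\tau$ therefore arises from fewer than $N$ pairs $(\sigma,b)$. By the Cauchy--Schwarz inequality, the squared norm of this part is at most $|X|\gamma^2N\|f\|^2$.
\end{proof}

\begin{theorem}\label{split}
For every $C$ and every $\eta>0$ there is an integer $M$ such that the following holds for all large $n$. Every nonzero tensor of size at most $Cn$ has a configuration and a partition $[n]=A_1\sqcup\cdots\sqcup A_M$ such that $|A_p|\le\eta n$ for all $p$, and at most $\eta n$ edges join different parts.
\end{theorem}

\begin{proof}
Choose $N\ge8C/\eta$ and $M\ge2N/\eta$. Let $f\in\F(X',Y')$ be given by Lemma \ref{shorten}. Pairing the legs, we identify $Y'$ with $X'$ and use the notation above for this set.

Let $\Pi$ be the projection of $\mathcal K$ onto the components $(\mu_c)$ in which some $\mu_c$ has more than $n/\gamma$ rows. We claim that
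\begin{equation}\label{vis}
\|\Pi Wf\|=o(1).
\end{equation}
Let $\F_0$ be the sum of the $\F_\mu$ with at most $n-h$ rows. The spectrum of $J_a$ on $\F_0$ lies in $[h-n,Cn]$. Let $\Pi_a$ be the spectral projection of $\gamma J'_a$ for $(-\infty,h/2-n]$, and let $G$ be the restriction of $\Pi_aW$ to $\F_0$. We argue as Davis and Kahan \cite{DaK}. By Lemma \ref{inter}, $(Cn-\gamma J'_a)G$ and $G(Cn-J_a)$ differ by an operator of norm $O(\sqrt n)$. Hence
$$(Cn+n-h/2)\|G\|\le(Cn+n-h)\|G\|+O(\sqrt n),$$
and so $\|G\|=O(\sqrt n/h)$.

A diagram with more than $n/\gamma$ rows has at least $h/(3\gamma)$ boxes of content at most $(h/2-n)/\gamma$. By (R3), $\Pi\le(3\gamma/h)\sum_a\Pi_a$. For a unit vector $f_0\in\F_0$ we obtain $\|\Pi Wf_0\|^2=O(n^2/h^3)=o(1)$. Together with Lemma \ref{shorten}(a), this proves \eqref{vis}.

Next we group the colors by their least entry, a device familiar from string algorithms \cite{SWA}. Say that $a$ {\em crosses} in the cell $(\chi,\chi')$ if $\chi(a)$ and $\chi'(a)$ have different least entries. Fix $\sigma$. If the cycle of $a$ has length at most $N$, then $a$ never crosses. Otherwise it crosses only if the first or the last of the $N+1$ independent labels $\xi(a),\ldots,\xi(\sigma^Na)$ is their unique minimum. This has probability at most $2/N$.

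By Markov's inequality, the cells with at most $4Cn/N\le\eta n/2$ crossing elements carry at least half of $\|Wf\|^2$. In view of \eqref{vis}, on one of these cells $f$ has a nonzero component $(\mu_c)$ in which every $\mu_c$ has at most $\lfloor n/\gamma\rfloor$ rows.

Choose disjoint sets $U_c\subseteq[n]$ of $\lfloor n/\gamma\rfloor$ vertices, one for each color. Consider the pairs $(\alpha,\beta)$ with $\alpha(a)\in U_{\chi(a)}$ and $\beta(a)\in U_{\chi'(a)}$ for all $a$. Only permutations in our cell contribute to $[f](\alpha,\beta)$. By (R1), applied to each color, one of these pairs is a configuration of $[f]$.

Let $A_p$ be the union of the $U_c$ for which $c$ has least entry $p$, and add the fewer than $\gamma$ unused vertices to $A_1$. Then $|A_p|\le Nn/M+\gamma\le\eta n$. At most $\eta n/2$ edges join different parts. By Lemma \ref{shorten}(b), passing to a configuration of the given tensor adds only $o(n)$ such edges.
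\end{proof}

\section{The least degree}\label{s7}

Before putting the pieces together, we record the upper bound. Substituting block matrices in the standard polynomial, as we do here, also underlies the Eulerian identities of \cite{STR}. We shall use the following observation of Razmyslov \cite{Raz}. If $\sum_la_lxb_l=\tr(x)g$ for all $x\in M_n(\C)$, then
\begin{equation}\label{raz}
\sum_lb_lx'a_l=\tr(gx')\cdot1\qquad\text{for all }x'\in M_n(\C).
\end{equation}
Indeed, multiplying either side by $x$ and taking the trace gives $\tr(x)\tr(gx')$.

\begin{proposition}\label{upper}
$d_n\le4n-1$ for all $n\ge2$.
\end{proposition}

\begin{proof}
Evaluate the standard polynomial $S_{4n-2}$ at the block matrices
$$\begin{pmatrix}y_i&0\\0&0\end{pmatrix}\ (1\le i\le2n-2),\qquad
\begin{pmatrix}0&u_iz\\0&0\end{pmatrix},\ \begin{pmatrix}0&0\\w_i&0\end{pmatrix}\ (1\le i\le n),$$
and let $f(z)$ be the upper left block. This is a noncommutative polynomial, homogeneous of degree $n$ in $z$.

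A singular $z$ is a product $z'z''$ of an $n\times(n-1)$ and an $(n-1)\times n$ matrix. Using the blocks $u_iz'$ and $z''w_i$, we see that $f(z)$ is then a block of a value of $S_{4n-2}$ on $M_{2n-1}(\C)$. It vanishes by the Amitsur--Levitzki theorem \cite{AL}. Since $\det z$ is irreducible of degree $n$, it follows that $f(z)=\det(z)g$, where $g=f(1)$.

Take $u_i=e_{1i}$ and $w_i=e_{i1}$, and let the $y_i$ be the matrices $e_{1j},e_{j1}$, $2\le j\le n$. The $(1,1)$ entry of $g$ is then $\pm(2n-1)!$, so $g\ne0$. The terms of $f(1+x)$ that are linear in $x$ give an identity $\sum_la_lxb_l=\tr(x)g$. Now \eqref{raz} provides a central polynomial of degree $4n-1$.
\end{proof}

\begin{theorem}\label{MT}
For every $\eps>0$ there is $n_0$ such that, for $n\ge n_0$ and every field $k$ of characteristic $0$, each central polynomial for $M_n(k)$ has degree greater than $(4-\eps)n$. Consequently,
$$\lim_{n\to\infty}\frac{d_n}n=4.$$
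\end{theorem}

\begin{proof}
Let $0<\eps<1$, let $n$ be large, and suppose that $d=d_n\le(4-\eps)n$. Take a multilinear central polynomial of degree $d$, and let $B$ be its scalar value. By Lemma \ref{local}, $B$ is admissible. Substituting $1$ for a variable gives a scalar-valued polynomial of degree $d-1\ge1$, which must be an identity. So $B$ is proper, as already observed in \cite{DK1}.

Let $\delta$ be given by Proposition \ref{leaves}. We may assume that $\delta\le\eps/12$. Choose a configuration of $B$ with a set $H$ of $l=\lfloor\delta n\rfloor$ leaves. The restriction of $B$ to the other $n-l$ vertices has size at most $5(n-l)$. Apply Theorem \ref{split} to it with $C=5$ and $\eta=\delta/24$. We obtain a configuration of $B$ in which $H$ still consists of leaves, and a partition of $[n]\setminus H$ into sets $A_1,\ldots,A_M$ with
$$|A_p|\le\eta n,\qquad\sum_ps(A_p)=d-l,\qquad\sum_p\kappa(A_p)\le l+\eta n .$$
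Here $M$ depends only on $\eps$. Hence
$$\sum_p\bigl(s(A_p)+3\kappa(A_p)-4|A_p|+1\bigr)\le d-4n+6l+3\eta n+M<0 .$$
So one of the parts, say $A$, satisfies $s(A)+3\kappa(A)<4|A|-1$. In particular $3s(A)<12\eta n\le l$, and thus there are at least $3s(A)$ leaves outside $A$. This contradicts Proposition \ref{four}.

The last assertion follows from Proposition \ref{upper}.
\end{proof}

The theorem also determines, asymptotically, the degree at which traces can be absorbed into noncommutative polynomials.

\begin{corollary}
Let $g$ be a noncommutative polynomial that is not an identity of $M_n(k)$, and let $x$ be a new variable. Suppose that $\tr(x)g$ agrees on $M_n(k)$ with a noncommutative polynomial. The least possible degree of $g$ is $(4+o(1))n$.
\end{corollary}

\begin{proof}
Comparing homogeneous components, we may write $\tr(x)g=\sum_la_lxb_l$ with $\deg a_lb_l\le\deg g$. By \eqref{raz}, $d_n\le\deg g+1$, and Theorem \ref{MT} gives the lower bound. The polynomial $g$ in the proof of Proposition \ref{upper} has degree $4n-2$.
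\end{proof}

Our proof does not give the exact value of $d_n$, since Proposition \ref{leaves} and Theorem \ref{split} are asymptotic statements. Proposition \ref{four}, on the other hand, has no error term: for a set of $j$ vertices that is left only once it gives the bound $4j-4$, which is the value of $d_j$ for $j=2,3$. We do not know whether $d_n\ge4n-4$ for all $n$.

\begin{thebibliography}{99}

\bibitem{AL} S. A. Amitsur, J. Levitzki, Minimal identities for algebras, {\em Proc. Amer. Math. Soc.} {\bf 1} (1950), 449--463.

\bibitem{Bon} S. Bondari, Constructing the polynomial identities and central identities of degree $<9$ of $3\times3$ matrices, {\em Linear Algebra Appl.} {\bf 258} (1997), 233--249.

\bibitem{BS} M. Bre\v sar, \v S. \v Spenko, Functional identities of one variable, arXiv:1307.2260.

\bibitem{DaK} C. Davis, W. M. Kahan, The rotation of eigenvectors by a perturbation. III, {\em SIAM J. Numer. Anal.} {\bf 7} (1970), 1--46.

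\bibitem{Dr} V. Drensky, New central polynomials for the matrix algebra, {\em Israel J. Math.} {\bf 92} (1995), 235--248.

\bibitem{DK1} V. Drensky, A. Kasparian, Polynomial identities of eighth degree for $3\times3$ matrices, {\em Annuaire Univ. Sofia Fac. Math. M\'ec.} {\bf 77} (1983), 175--195.

\bibitem{DK2} V. Drensky, A. Kasparian, A new central polynomial for $3\times3$ matrices, {\em Comm. Algebra} {\bf 13} (1985), 745--752.

\bibitem{DKo} V. Drensky, B. Kostadinov, Central polynomials of minimal degree for matrices, arXiv:2601.07750.

\bibitem{DP} V. Drensky, G. M. Piacentini Cattaneo, A central polynomial of low degree for $4\times4$ matrices, {\em J. Algebra} {\bf 168} (1994), 469--478.

\bibitem{F1} E. Formanek, Central polynomials for matrix rings, {\em J. Algebra} {\bf 23} (1972), 129--132.

\bibitem{F2} E. Formanek, {\em The polynomial identities and invariants of $n\times n$ matrices}, CBMS Regional Conf. Ser. in Math. 78, Amer. Math. Soc., 1991.

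\bibitem{Gar} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, {\em Ann. of Math.} {\bf 97} (1973), 375--423.

\bibitem{Kap} I. Kaplansky, ``Problems in the theory of rings'' revisited, {\em Amer. Math. Monthly} {\bf 77} (1970), 445--454.

\bibitem{OV} A. Okounkov, A. Vershik, A new approach to representation theory of symmetric groups, {\em Selecta Math.} {\bf 2} (1996), 581--605.

\bibitem{Pro} C. Procesi, {\em Lie groups. An approach through invariants and representations}, Springer, 2007.

\bibitem{Raz} Yu. P. Razmyslov, On a problem of Kaplansky, {\em Math. USSR Izv.} {\bf 7} (1973), 479--496.

\bibitem{SWA} S. Schleimer, D. S. Wilkerson, A. Aiken, Winnowing: local algorithms for document fingerprinting, {\em Proc. ACM SIGMOD} (2003), 76--85.

\bibitem{Swan} R. G. Swan, An application of graph theory to algebra, {\em Proc. Amer. Math. Soc.} {\bf 14} (1963), 367--373.

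\bibitem{STR} J. Szigeti, Z. Tuza, G. R\'ev\'esz, Eulerian polynomial identities on matrix rings, {\em J. Algebra} {\bf 161} (1993), 90--101.

\end{thebibliography}

\end{document}
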